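\documentclass[reqno,centertags,a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Generic growth for the NLS equation with third order dispersion]{Generic growth of Sobolev norms and decay of the effective radius of analyticity for the nonlinear Schr\"odinger equation with third order dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial value problem
\[
\p_t v+i\alpha\p_x^2v+\beta\p_x^3v+i\gamma|v|^2v=0,\qquad v(x,0)=v_0(x),\qquad x,t\in\R,
\]
where $\alpha,\beta,\gamma$ are real and $\beta\gamma\neq0$. We prove that its flow can carry almost all the mass of a solution, however small that mass is, from a fixed frequency to an arbitrarily high one. As a consequence, for a dense $G_\delta$ set of analytic data, every Sobolev norm of positive order of the solution is unbounded in time.

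For the same data, the largest radius $\sigma$ at which the Gevrey norm stays below a given constant tends to zero along a sequence of times. We also prove that, for all analytic data, this radius is at least $cT^{-1/2}$ at large times $T$. The best previous bound was $cT^{-2}$.
\end{abstract}

\maketitle

\section{Introduction}

This work concerns the initial value problem (IVP) for the cubic nonlinear Schr\"odinger equation with third order dispersion (tNLS equation)
\begin{equation}\label{tNLS}
\left\{\begin{array}{l}
\p_t v+i\alpha\p_x^2v+\beta\p_x^3v+i\gamma|v|^2v=0,\quad x,t\in\R,\\
v(x,0)=v_0(x),
\end{array}\right.
\end{equation}
with $v$ complex valued, $\alpha,\beta,\gamma\in\R$ and $\beta\gamma\ne0$. Its phase function $\phi(\xi)=\alpha\xi^2+\beta\xi^3$ has an inflection point at $\xi_0=-\alpha/(3\beta)$. The equation is the standard model for pulses in an optical fiber near this zero-dispersion frequency \cite{Agr}.

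Smooth solutions conserve the mass, the momentum and the Hamiltonian,
\[
\int|v|^2dx,\qquad \im\int\overline v\,\p_xv\,dx,\qquad \int\phi|\widehat v|^2d\xi-\frac\gamma2\int|v|^4dx,
\]
where $\widehat v$ is the unitary Fourier transform in $x$. The IVP \eqref{tNLS} is locally \cite{Car} and globally \cite{CP} well-posed in $H^s(\R)$ for $s>-\frac14$. None of the three quantities controls a derivative of $v$. For $\beta=0$, $\alpha\neq0$, by contrast, the equation is completely integrable and its conservation laws bound every $H^m$ norm for all time.

For $\sigma\ge0$ and $s\in\R$, the Gevrey class $G^{\sigma,s}(\R)$ is defined by the norm
\[
\|f\|_{G^{\sigma,s}}=\|e^{\sigma|\xi|}(1+|\xi|)^s\widehat f\,\|_{L^2}.
\]
If $\sigma>0$, its elements extend holomorphically to the strip $|\im z|<\sigma$. Given analytic data, one asks for which $\sigma(T)$ the solution stays in $G^{\sigma(T),s}$ up to time $T$. For the KdV equation, Bona, Gruji\'c and Kalisch \cite{BGK} found an algebraic lower bound, which was improved by Selberg and Silva \cite{SS} and by Huang and Wang \cite{HW} using almost conserved quantities. Baldasso and Correia \cite{BC} reached $cT^{-(1/2+\varepsilon)}$ for defocusing NLS and generalized KdV equations. For the tNLS equation, Figueira and Panthee \cite{FP} obtained $cT^{-(4+\varepsilon)}$, and Getachew \cite{Get} improved this to $cT^{-2}$.

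An almost conservation law works by keeping the Gevrey norm bounded. The quantity it estimates is therefore
\[
\sigma_B(t):=\sup\{\sigma\ge0:\ \|v(t)\|_{G^{\sigma,0}}\le B\},\qquad B>\|v_0\|_{L^2},
\]
which we call the \textbf{effective radius of analyticity}. All the above bounds tend to zero as $T\to\infty$, while for the periodic KdV equation integrability gives a bound independent of time \cite{KP}. This raises two questions. Does the effective radius of solutions to \eqref{tNLS} really decay? Can a solution move its mass to arbitrarily high frequencies?

The second question is the analogue for \eqref{tNLS} of Bourgain's problem on the growth of Sobolev norms \cite{Bou}. For the cubic NLS equation, large finite growth on $\mathbb T^2$ was proved by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Unbounded orbits were found on $\R\times\mathbb T^2$ in \cite{HPTV}, and on $\mathbb T^2$ in a recent preprint of Chen \cite{Chen2}. On the line, turbulent orbits are known for nonlocal models, such as the Szeg\H{o} \cite{GP}, Calogero--Moser \cite{GL} and half-wave \cite{Chen1} equations. We know of no earlier example with arbitrarily small data for a local semilinear dispersive equation with constant coefficients on the line.

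We answer both questions in the affirmative. The first result describes an almost complete transfer of mass.

\begin{theorem}\label{thm-transfer}
Let $M>0$, $0<k<K$ and $\varepsilon>0$. There are a time $T>1/\varepsilon$ and a Schwartz function $v_0$, with $\|v_0\|_{L^2}^2\le M+\varepsilon$ and $\widehat{v_0}$ supported in $\{|\xi-\xi_0|\le K+1\}$, such that the solution of \eqref{tNLS} satisfies
\[
\int_{||\xi-\xi_0|-k|<\varepsilon}|\widehat v(\xi,0)|^2d\xi\ge M-\varepsilon,\qquad
\int_{||\xi-\xi_0|-K|<\varepsilon}|\widehat v(\xi,T)|^2d\xi\ge M-\varepsilon .
\]
\end{theorem}

The next two theorems concern the global behavior of solutions. We write $D=-i\p_x$.

\begin{theorem}\label{thm-growth}
Let $X=G^{\sigma_0,s_0}(\R)$ with $\sigma_0>0$, $s_0\in\R$, or $X=H^{s_0}(\R)$ with $s_0\ge0$. Let $\Phi:\R\to[0,\infty)$ be continuous, with $\Phi(\xi)\to\infty$ as $|\xi|\to\infty$. For all $v_0$ in a dense $G_\delta$ subset of $X$, the solution of \eqref{tNLS} satisfies
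\[
\limsup_{t\to\pm\infty}\|\Phi(D)v(t)\|_{L^2}=\infty .
\]
In particular, taking $\Phi(\xi)=\log(2+|\xi|)$, generic data satisfy
\[
\limsup_{t\to\pm\infty}\|v(t)\|_{H^s}=\infty\qquad\text{for every } s>0.
\]
\end{theorem}

\begin{theorem}\label{thm-radius}
Let $\sigma_0>0$.

\textup{(i)} For all $v_0$ in a dense $G_\delta$ subset of $G^{\sigma_0,0}(\R)$ and all $B>\|v_0\|_{L^2}$,
\[
\liminf_{t\to\pm\infty}\sigma_B(t)=0 .
\]

\textup{(ii)} For every $v_0\in G^{\sigma_0,0}(\R)$ and $T>0$,
\[
v\in C([-T,T];G^{\sigma(T),0}),\qquad \sigma(T)=\min\{\sigma_0,\,c(1+T)^{-\frac12}\},
\]
where $c>0$ depends only on $\alpha,\beta,\gamma,\sigma_0$ and $\|v_0\|_{G^{\sigma_0,0}}$. Moreover, $\inf_t(1+|t|)^{1/2}\sigma_B(t)>0$ for every $B>\|v_0\|_{L^2}$.
\end{theorem}

\begin{remark}
It is observed in \cite{FP} that no sign-definite conserved quantity is available for \eqref{tNLS} at the $H^1$ level. By Theorem \ref{thm-growth}, no conserved quantity controls any Sobolev norm of positive order, even for small analytic data.
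\end{remark}

\begin{remark}
Theorem \ref{thm-radius}(i) rules out a time-independent bound in any analytic Gevrey norm. It does not assert that complex singularities approach the real axis, and we leave that question open. We obtain no rate of growth, and we do not claim that the exponent $\frac12$ is optimal.
\end{remark}

The transfer uses the resonance between the pairs of frequencies $\xi_0\pm k$ and $\xi_0\pm k'$, known in optics as four-wave mixing. The difficulty is that the two pairs travel at different speeds. They cross only once, and a small wave is amplified only by a bounded factor. We use many intermediate frequencies and arrange that any two waves exchange their masses when they cross. The divergence of the harmonic series makes this possible with arbitrarily little initial mass in the auxiliary waves.

The waves must also meet with the right phases. To achieve this we cut them into many weak pulses, separated by long free flights. During a flight, self-phase modulation turns a tiny change of amplitude into an arbitrary change of phase. A fixed point argument makes the resulting choices of amplitude compatible with one another.

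Several ideas are borrowed. The use of a resonant model to produce growth follows \cite{CKSTT}, and the use of Baire's theorem follows \cite{Hani,GG}. The resonant system is justified by standard geometric optics \cite{JMR,KSM}. The control of the phases is inspired by the anti-integrable limit of twist maps \cite{AA}. Passing from probability measures to oscillating data is in the spirit of \cite{MPT,Sch}. For Theorem \ref{thm-radius}(ii) we combine the hyperbolic cosine weight of \cite{DMT} with a correction term, as in \cite{HW}.

Section \ref{S2} collects the local theory. Section \ref{S3} derives the resonant system, and Section \ref{S4} constructs solutions of that system which transfer mass. Theorems \ref{thm-transfer} and \ref{thm-growth} are proved in Section \ref{S5}, and Theorem \ref{thm-radius} in Section \ref{S6}.

\section{Preliminaries and local theory}\label{S2}

The substitution $v(x,t)=e^{i(\xi_0x+\phi(\xi_0)t)}w(x+\phi'(\xi_0)t,t)$ turns \eqref{tNLS} into $i\p_tw=-\beta D^3w+\gamma|w|^2w$. Reflection in $x$ changes the sign of $\beta$, and complex conjugation changes the sign of $\gamma$. After multiplying $t$ and $w$ by positive constants, we arrive at
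\begin{equation}\label{eq}
i\p_tu=D^3u+|u|^2u .
\end{equation}
At corresponding times, $|\widehat v(\xi_0+\xi)|$ is a constant multiple of $|\widehat u(\pm\xi)|$. It therefore suffices to prove the theorems for \eqref{eq}, where $\xi_0=0$. Note that $\overline{u(-x,-t)}$ solves \eqref{eq} whenever $u$ does. This symmetry conjugates the Fourier transform, so we only need to treat positive times.

For $\kappa\in\R$ put $u_\kappa=e^{\kappa D}u$. Since $e^{\kappa D}$ preserves products and $e^{\kappa D}\overline u=\overline{u_{-\kappa}}$, we have
\begin{equation}\label{shift}
i\p_tu_\kappa=D^3u_\kappa+u_\kappa^2\,\overline{u_{-\kappa}} .
\end{equation}

\begin{lemma}\label{lwp}
There are absolute constants $c_0,C_0>0$ with the following property. If $\sigma\ge0$, $\|u_0\|_{G^{\sigma,0}}\le A$ and $T_0=c_0A^{-3}$, then \eqref{eq} has a unique solution $u\in C([0,T_0];G^{\sigma,0})$ with $u(0)=u_0$ and
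\begin{equation}\label{lwp-bound}
\sup_{|\kappa|\le\sigma}\big(\|u_\kappa\|_{L^\infty_tL^2_x}+\|u_\kappa\|_{L^6_tL^\infty_x}\big)\le C_0A .
\end{equation}
It depends on $u_0$ in a Lipschitz manner. If $u_0\in G^{\sigma,s}$ with $s\ge0$, then $u\in C([0,T_0];G^{\sigma,s})$.
\end{lemma}

\begin{proof}
We use the Strichartz estimate $\|e^{-itD^3}f\|_{L^6_tL^\infty_x}\le C\|f\|_{L^2}$ from \cite{KPV} and H\"older's inequality on $[0,T_0]$,
\begin{equation}\label{tri}
\|fgh\|_{L^1_tL^2_x}\le T_0^{2/3}\|f\|_{L^6_tL^\infty_x}\|g\|_{L^6_tL^\infty_x}\|h\|_{L^\infty_tL^2_x}.
\end{equation}
By \eqref{shift}, they show that the Duhamel map is a contraction on the ball \eqref{lwp-bound}. The last assertion follows from the tame product estimate in $H^s\cap L^\infty$ and Gronwall's inequality, applied to $u_{\pm\sigma}$.
\end{proof}

Taking $\sigma=0$ and using conservation of mass, we get a global flow $S(t)$ which is continuous on $L^2$ and preserves $H^s$ for $s\geq 0$.

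\begin{lemma}\label{stab}
Let $U\in C([0,T];H^1)$ solve $i\p_tU=D^3U+|U|^2U+E$, and suppose that $\|U(t)\|_{H^1}\le A$ or $\|U(t)\|_{W^{1,\infty}}\le A$ on $[0,T]$. If $u_0\in H^1$, then $d(t)=\|S(t)u_0-U(t)\|_{H^1}$ satisfies
\[
d(t)\le d(0)+\int_0^t\|E\|_{H^1}dt'+C\int_0^t(A^2+d^2)\,d\;dt' .
\]
\end{lemma}

\begin{proof}
Apply Duhamel's formula to the difference. The space $H^1$ is an algebra, and multiplication by $U$ or $\overline U$ has norm at most $CA$ on it.
\end{proof}

\section{The resonant system}\label{S3}

Let $0<k_0<\dots<k_n$ and $c_j=3k_j^2$. We will see that long waves with frequencies $\pm k_j$ are governed by
\begin{equation}\label{res}
i(\p_t+c_j\p_x)a_j=\frac32|a_j|^2a_j+\sum_{l\ne j}\big(2|a_l|^2a_j+a_l^2\,\overline{a_j}\big),\qquad 0\le j\le n .
\end{equation}

\begin{proposition}\label{wkb}
Let $(a_j)$ be a smooth, compactly supported solution of \eqref{res} on $\R\times[0,T_*]$. There are solutions $u^\lambda$ of \eqref{eq}, whose initial data are Schwartz functions with Fourier support in $\{|\xi|\le k_n+1\}$, such that
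\[
\lim_{\lambda\to0^+}\int g(\xi)|\widehat{u^\lambda}(\xi,t/\lambda)|^2d\xi=\sum_{j=0}^n\frac{g(k_j)+g(-k_j)}2\,\|a_j(t)\|_{L^2}^2
\]
for every $t\in[0,T_*]$ and every bounded continuous function $g$.
\end{proposition}

\begin{proof}
For $\xi=\pm k_j$ let $A_\xi=a_j/\sqrt2$ and $\psi_\xi=e^{i(\xi x-\xi^3t)}$. Below, frequencies range over $\{\pm k_0,\dots,\pm k_n\}$, and the amplitudes and their derivatives are evaluated at $(\lambda x,\lambda t)$. Put $U_0=\lambda^{1/2}\sum A_\xi\psi_\xi$. Since $\overline{\psi_\xi}=\psi_{-\xi}$ and $A_{-\xi}=A_\xi$,
\begin{align}
(i\p_t-D^3)U_0&=\lambda^{3/2}\sum\big[i(\p_t+3\xi^2\p_x)A_\xi\big]\psi_\xi+O(\lambda^{5/2}),\label{w1}\\
|U_0|^2U_0&=\lambda^{3/2}\sum A_{\xi_1}\overline{A_{\xi_2}}A_{\xi_3}\,\psi_{\xi_1}\psi_{\xi_2}\psi_{\xi_3}.\label{w2}
\end{align}
The operator $i\p_t-D^3$ multiplies $\psi_{\xi_1}\psi_{\xi_2}\psi_{\xi_3}$ by $-\Omega$, where
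\[
\Omega=(\xi_1+\xi_2+\xi_3)^3-\xi_1^3-\xi_2^3-\xi_3^3=3(\xi_1+\xi_2)(\xi_2+\xi_3)(\xi_1+\xi_3).
\]
Thus $\Omega=0$ exactly for the permutations of triples $(\xi,k_l,-k_l)$, and then the product of the exponentials is $\psi_\xi$. Let $\xi=\pm k_j$. If $l\ne j$, the six permutations contribute $(2|a_l|^2a_j+a_l^2\overline{a_j})/\sqrt2$. If $l=j$, the three permutations contribute $\frac32|a_j|^2a_j/\sqrt2$. By \eqref{res}, the terms of \eqref{w2} with $\Omega=0$ add up to the main term of \eqref{w1}. Hence
\[
U=U_0-\lambda^{3/2}\sum_{\Omega\ne0}\Omega^{-1}A_{\xi_1}\overline{A_{\xi_2}}A_{\xi_3}\,\psi_{\xi_1}\psi_{\xi_2}\psi_{\xi_3}
\]
solves \eqref{eq} on $[0,T_*/\lambda]$ up to an error $E$ which is $O(\lambda^{5/2})$ in $W^{1,\infty}$ and is supported in $|x|\le C/\lambda$. We obtain
\[
\|E\|_{H^1}\le C\lambda^2,\qquad\|U\|_{W^{1,\infty}}\le C\lambda^{1/2},\qquad\|U-U_0\|_{H^1}\le C\lambda .
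\]

Take $\chi\in C_c^\infty((-k_n-1,k_n+1))$ equal to $1$ near $[-k_n,k_n]$, and let $u^\lambda(0)=\chi(D)U_0(0)$. The functions $\widehat{a_j}(\cdot,0)$ decay rapidly, so $\|u^\lambda(0)-U(0)\|_{H^1}\le C\lambda$. As long as $d\le\lambda^{1/2}$, Lemma \ref{stab} gives $d(t)\le C\lambda+C\lambda\int_0^td$. By Gronwall's inequality and continuity, $d\le C\lambda$ on $[0,T_*/\lambda]$ for small $\lambda$. We may therefore replace $u^\lambda$ by $U_0$ in the statement. For $U_0$ the claim follows from
\[
\widehat{U_0}(\xi',t/\lambda)=\sum_\xi\lambda^{-1/2}\widehat{A_\xi}\Big(\frac{\xi'-\xi}\lambda,t\Big)e^{-i\xi^3t/\lambda}.\qedhere
\]
\end{proof}

We now choose the frequencies and the masses. Given $M>0$, $0<k<K$ and $n\ge1$, let
\[
V=3K^2-3k^2,\qquad\delta=V/n,\qquad c_j=3k^2+j\delta,
\]
so that $k_0=k$ and $k_n=K$. Define $\mu_0>\mu_1>\dots>\mu_n>0$ by
\begin{equation}\label{mu}
\mu_0=M,\qquad \mu_{r-1}-\mu_r=\frac{\mu_r^2}{r\delta}.
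\end{equation}

\begin{lemma}\label{seeds}
For fixed $M$ and $V$, we have $\sum_{r=1}^n\mu_r\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $Y_m=\mu_{4^m}/\delta$. Summing \eqref{mu} over $4^m<r\le4^{m+1}$, where $\sum1/r\ge1$, we get
\[
Y_m\ge Y_{m+1}+Y_{m+1}^2 .
\]
Let $L$ be the largest integer with $4^L\le n^{1/3}$. Fix $\varepsilon>0$ and an integer $m_0\ge2/\varepsilon^2$, and take $n$ so large that $L>m_0$. If $Y_L\ge\varepsilon$, then $Y_{L-m_0}\ge2$, and hence $\log_2Y_0\ge2^{L-m_0}\ge2^{-m_0-1}n^{1/6}$. This is impossible for large $n$, because $Y_0\le Mn/V$. Thus $Y_L\to0$. Since $\mu_1^2\le M\delta$, we conclude that
\[
\sum_{r=1}^n\mu_r\le4^L\mu_1+n\delta Y_L\le\sqrt{MV}\,n^{-1/6}+VY_L\longrightarrow0.\qedhere
\]
\end{proof}

\section{Transfer of mass in the resonant system}\label{S4}

The aim of this section is to show that \eqref{res} can reverse the order of the masses $\mu_j$.

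\begin{proposition}\label{reverse}
Fix $M,k,K,n$ as above and let $\varepsilon>0$. There are $T_*>0$ and a smooth, compactly supported solution of \eqref{res} on $\R\times[0,T_*]$ such that
\[
\big|\|a_j(0)\|_{L^2}^2-\mu_j\big|<\varepsilon,\qquad\big|\|a_j(T_*)\|_{L^2}^2-\mu_{n-j}\big|<\varepsilon,\qquad0\le j\le n.
\]
\end{proposition}

Throughout the section $N$ is a sufficiently large integer, and
\[
\eta=N^{-1/2},\qquad\tau=N^5,\qquad T_*=2n\tau .
\]
The constants $c,C>0$, and those implicit in $O(\cdot)$, depend only on $M,k,K,n$. The constants $c_N,C_N>0$ may also depend on $N$.

\subsection{The schedule of collisions}
We divide the $j$-th wave into $N$ pulses, indexed by $p=(j,h)$ with $1\le h\le N$. To $p$ we attach the line $x=x_p+c_pt$, where
\[
c_p=c_j,\qquad x_p=\delta\Big(\frac h{4N}-j^2\Big).
\]
If $q=(l,h')$ and $l\ne j$, the lines of $p$ and $q$ cross at the time
\[
t_{pq}=j+l+\frac{h'-h}{4N(j-l)},\qquad|t_{pq}-j-l|<\frac14 .
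\]
Thus $p$ meets the other groups in increasing order of $l$, and it meets only one line at a time. Let $t_1<\dots<t_Q$ be all the crossing times, and $t_0=0$. They are multiples of $1/(4Nn!)$ in $[0,2n-\frac34]$, so $Q\le CN$ and $t_\nu-t_{\nu-1}\ge c/N$. We say that $p$ and $q$ \emph{collide at step} $\nu$ if $t_{pq}=t_\nu$.

Define target masses by $m_p^0=\mu_j$ for $p=(j,h)$ and the following rule. If $p=(j,h)$ and $q=(l,h')$ collide at step $\nu$ and $r=j-l>0$, then
\[
m_p^\nu=m_p^{\nu-1}+\frac{\mu_{r-1}-\mu_r}N,\qquad m_q^\nu=m_q^{\nu-1}-\frac{\mu_{r-1}-\mu_r}N .
\]
A pulse that does not collide keeps its target mass. As a pulse of group $j$ crosses the successive groups, its target mass runs through $\mu_j,\mu_{j-1},\dots,\mu_0,\mu_1,\dots,\mu_{n-j}$. Therefore
\begin{equation}\label{targets}
\mu_n\le m_p^\nu\le M,\qquad m_p^Q=\mu_{n-j},
\end{equation}
and in the above collision both $m_p^{\nu-1}$ and $m_q^{\nu-1}$ lie in $[\mu_r,\mu_{r-1}]$. We can then define target phases $\theta_p^\nu=0$ and $\theta_q^\nu\in[0,\frac\pi{12}]$ by $\sin2\theta_q^\nu=\mu_r^2/(2m_p^{\nu-1}m_q^{\nu-1})$. By \eqref{mu}, whenever $p$ and $q$ collide at step $\nu$, in either order,
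\begin{equation}\label{rule}
m_p^\nu-m_p^{\nu-1}=\frac{2m_p^{\nu-1}m_q^{\nu-1}}{N|c_p-c_q|}\sin2(\theta_q^\nu-\theta_p^\nu),\qquad\cos2(\theta_q^\nu-\theta_p^\nu)\ge\frac12 .
\end{equation}

We dilate this configuration by $\tau$ and look for a solution of the form
\begin{equation}\label{ansatz}
a_j(x,t)=N^{-1/2}\sum_{p:\,c_p=c_j}b_p(x-\tau x_p-c_pt,\,t),
\end{equation}
with $b_p(\cdot,t)$ supported in $[0,1]$. The summands have disjoint supports.

A \emph{field} is a family $F=(\rho_p,\zeta_p)_p$ of bounded Borel functions on $[0,1]\times[0,T_*]$, with $\rho_p$ real and $\zeta_p$ complex, extended by zero for $y\notin[0,1]$. It defines the coefficients
\begin{equation}\label{coef}
(R_p^F,Z_p^F)(y,t)=\sum_{q:\,c_q\ne c_p}(\rho_q,\zeta_q)\big(y+(c_p-c_q)(t-\tau t_{pq}),\,t\big)
\end{equation}
and, for each $p$ and $y\in[0,1]$, the ordinary differential equation
\begin{equation}\label{ode}
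iN\dot z=\frac32|z|^2z+2R_p^F(y,t)z+Z_p^F(y,t)\overline z .
\end{equation}
The functions \eqref{ansatz} solve \eqref{res} precisely when every $b_p(y,\cdot)$ solves \eqref{ode} for the field $F=(|b_q|^2,b_q^2)_q$.

For $1\le\nu\le Q$ let $t_\nu^\pm=\tau t_\nu\pm1/\delta$ and $I_\nu=[t_\nu^-,t_\nu^+]$, and put $t_0^+=0$. Then
\begin{equation}\label{gap}
t_\nu^--t_{\nu-1}^+\ge cN^4 .
\end{equation}
If $p$ and $q$ collide at step $\nu$, the term of \eqref{coef} with index $q$ has its first argument in $[0,1]$ exactly on a subinterval of $I_\nu$ of length $1/|c_p-c_q|$. The other terms vanish on $I_\nu$.

\subsection{Trajectories in a prescribed field}
Introduce the tolerances
\[
e_\nu=(4M+1)\,\eta\,\Big(1+\frac{12M}{\delta N}\Big)^\nu,\qquad0\le\nu\le Q .
\]
Since $Q\le CN$, we have $e_\nu\le C\eta$. Let $\K$ be the set of fields, continuous on $[0,1]\times[0,T_*]$, such that
\begin{itemize}
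\item[(K1)] $\rho_p$ and $\zeta_p$ are bounded in modulus by $2M$ and are $1$-Lipschitz in $t$;
\item[(K2)] $|\zeta_p-m_p^{\nu-1}e^{2i\theta_p^\nu}|\le2e_{\nu-1}$ on $[0,1]\times I_\nu$ whenever $p$ collides at step $\nu$.
\end{itemize}
This set is convex and closed in the uniform norm. It is nonempty, since by \eqref{gap} the constants in (K2) can be interpolated linearly in $t$.

For $F\in\K$ and $0\le s\le\sqrt{2M}$, let $z(t)=z_p^F(y,t;s)$ solve \eqref{ode} with $z(0)=s$. We have
\begin{equation}\label{action}
\frac d{dt}|z|^2=\frac2N\im\big(Z_p^F\,\overline z^2\big),\qquad\int_0^{T_*}|Z_p^F|\,dt\le CN .
\end{equation}
Hence $z$ exists on $[0,T_*]$, and
\begin{equation}\label{apriori}
cs\le|z|\le Cs,\qquad|\dot z|\le C/N .
\end{equation}
For $s$ in the compact interval $J_p=\{s>0:|s^2-m_p^0|\le\eta\}$, put
\[
W_p^F(y,s)=\prod_\nu\Big(2\eta-\Big|\frac{z(t_\nu^-)}{|z(t_\nu^-)|}-e^{i\theta_p^\nu}\Big|\Big)_+,
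\]
where the product runs over the steps at which $p$ collides. The first lemma says that a trajectory with the right phases also has the right amplitudes.

\begin{lemma}\label{follow}
Let $F\in\K$, $s\in J_p$ and $W_p^F(y,s)>0$. Then
\begin{equation}\label{track}
\big||z(t_\nu^+)|^2-m_p^\nu\big|\le e_\nu,\qquad0\le\nu\le Q,
\end{equation}
and $(|z|^2,z^2)$ obeys the bounds required of $(\rho_p,\zeta_p)$ in \textup{(K1)} and \textup{(K2)}.
\end{lemma}

\begin{proof}
The case $\nu=0$ is clear. Assume \eqref{track} for $\nu-1$. The modulus of $z$ is constant between collisions, so we may suppose that $p$ collides with some $q$ at step $\nu$. Since $W_p^F(y,s)>0$,
\[
|z(t_\nu^-)^2-m_p^{\nu-1}e^{2i\theta_p^\nu}|\le e_{\nu-1}+4M\eta .
\]
By \eqref{apriori}, $z^2$ varies by at most $C/N\le\eta$ on $I_\nu$. Thus $|z^2-m_p^{\nu-1}e^{2i\theta_p^\nu}|\le2e_{\nu-1}$ on $I_\nu$, which is the bound in (K2). Using (K1) and (K2) for $\zeta_q$, we find that
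\[
\big|Z_p^F\,\overline z^2-m_p^{\nu-1}m_q^{\nu-1}e^{2i(\theta_q^\nu-\theta_p^\nu)}\big|\le6Me_{\nu-1}
\]
on a subinterval of $I_\nu$ of length $1/|c_p-c_q|\le1/\delta$, while $Z_p^F=0$ on the rest of $I_\nu$. Now \eqref{action} and \eqref{rule} give
\[
\big||z(t_\nu^+)|^2-m_p^\nu\big|\le e_{\nu-1}+\frac{12M}{\delta N}e_{\nu-1}=e_\nu .
\]
Finally, $|z|^2\le M+C\eta$ on $[0,T_*]$, and together with \eqref{apriori} this gives (K1).
\end{proof}

The second lemma says that such trajectories always exist.

\begin{lemma}\label{steer}
For all $F\in\K$, $p$ and $y\in[0,1]$, there is $s\in J_p$ with $W_p^F(y,s)\ge\eta^Q$.
\end{lemma}

\begin{proof}
We use the following fact. If the image of a continuous real function on a compact interval contains $[a,b]$, then some compact subinterval is mapped onto $[a,b]$, with endpoints going to endpoints.

Let $\nu$ be $0$ or a step at which $p$ collides. We construct inductively a compact interval $J\subset J_p$ such that
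\begin{itemize}
\item[(a)] for $s\in J$, and each step $\nu'\le\nu$ at which $p$ collides, $\arg z(t_{\nu'}^-)$ is within $\eta$ of $\theta_p^{\nu'}$ modulo $2\pi$;
\item[(b)] the function $s\mapsto|z(t_\nu^+)|^2$ has oscillation at least $N^{-2}$ on $J$.
\end{itemize}
For $\nu=0$ take $J=J_p$. Property (a) at the last collision proves the lemma.

Suppose that $J$ has been found for $\nu_0$, and that the next collision of $p$ is with $q$ at step $\nu$. Shrink $J$ so that $|z(t_{\nu_0}^+)|^2$ ranges over an interval of length exactly $N^{-2}$. By (a) and \eqref{apriori}, or because $z(0)>0$ if $\nu_0=0$, a continuous branch of $\arg z(t_{\nu_0}^+)$ has oscillation at most $1$ on $J$. The coefficients \eqref{coef} vanish between the two collisions, so
\[
z(t_\nu^-)=z(t_{\nu_0}^+)\exp\Big(-\frac{3i}{2N}|z(t_{\nu_0}^+)|^2(t_\nu^--t_{\nu_0}^+)\Big).
\]
By \eqref{gap}, a continuous branch of $\arg z(t_\nu^-)$ has oscillation at least $cN-1>4\pi$ on $J$. Shrink $J$ again, so that a branch of this argument maps it onto $[\theta_p^\nu-\eta,\theta_p^\nu+\eta]$, with endpoints going to endpoints. This gives (a).

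Let $z_\pm$ be the values of $z(t_\nu^-)$ at the endpoints of $J$, with arguments $\theta_p^\nu\pm\eta$. Then $|z_+|\ge c$ and $||z_+|^2-|z_-|^2|\le N^{-2}$. The number $\mathcal Z=\int_{I_\nu}Z_p^F(y,t)\,dt$ does not depend on $s$. By \eqref{action} and \eqref{apriori},
\[
|z(t_\nu^+)|^2=|z(t_\nu^-)|^2+\frac2N\im\Big(\mathcal Z\,\overline{z(t_\nu^-)}^{\,2}\Big)+O(N^{-2}).
\]
The values of $|z(t_\nu^+)|^2$ at the two endpoints therefore differ by
\begin{equation}\label{twist}
\frac4N|z_+|^2\sin(2\eta)\re\big(\mathcal Ze^{-2i\theta_p^\nu}\big)+O(N^{-2}).
\end{equation}
From (K2), \eqref{targets} and \eqref{rule} we get
\[
\re\big(\mathcal Ze^{-2i\theta_p^\nu}\big)\ge\frac{\frac12m_q^{\nu-1}-2e_{\nu-1}}{|c_p-c_q|}\ge c .
\]
Thus \eqref{twist} is at least $cN^{-3/2}-CN^{-2}\ge N^{-2}$, which is (b).
\end{proof}

\subsection{A self-consistent field}
We first record how trajectories depend on the field. Let $P_p^F(y,t)=\int_0^t(R_p^F,Z_p^F)(y,t')\,dt'$. The contribution of $q$ to $P_p^F(y,t)$ is
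\begin{equation}\label{prim}
\frac1{|c_p-c_q|}\int_{\{y'\in[0,1]:\ t'\le t\}}(\rho_q,\zeta_q)(y',t')\,dy',\qquad\text{where } t'=\tau t_{pq}+\frac{y'-y}{c_p-c_q}.
\end{equation}
Consequently, if $F$ is bounded and Lipschitz in $t$, then $P_p^F$ is Lipschitz in $(y,t)$, with a constant depending only on $N$ and on those two bounds. No regularity of $F$ in $y$ is needed. Also, for a Lipschitz function $g$, integration by parts gives
\begin{multline}\label{parts}
\Big|\int_0^t\big[(R_p^F,Z_p^F)(y,t')-(R_p^{\tilde F},Z_p^{\tilde F})(\tilde y,t')\big]g(t')\,dt'\Big|\\
\le\big(\|g\|_\infty+T_*\|g'\|_\infty\big)\,\big\|P_p^F(y,\cdot)-P_p^{\tilde F}(\tilde y,\cdot)\big\|_\infty .
\end{multline}
Apply this with $g=z$ and $g=\overline z$ in the integral form of \eqref{ode}, and use Gronwall's inequality. For $F,\tilde F\in\K$ we obtain
\begin{equation}\label{lip}
\big|z_p^F(y,t;s)-z_p^{\tilde F}(\tilde y,t;\tilde s)\big|\le C_N\big(|y-\tilde y|+|s-\tilde s|+\|F-\tilde F\|_\infty\big).
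\end{equation}

By \eqref{lip} and the lower bound in \eqref{apriori}, $W_p^F(y,s)$ is Lipschitz in $(F,y,s)\in\K\times[0,1]\times J_p$. Lemma \ref{steer} then yields $\int_{J_p}W_p^F(y,s)\,ds\ge c_N$, uniformly in $F$ and $y$. We can thus define probability measures on $J_p$ by
\[
d\pi_{p,y}^F(s)=\frac{W_p^F(y,s)\,ds}{\int_{J_p}W_p^F(y,s')\,ds'},
\]
and their densities are Lipschitz in $(F,y,s)$.

\begin{lemma}\label{fixed}
There is $F=(\rho_p,\zeta_p)_p\in\K$ such that, for all $p,y,t$,
\begin{equation}\label{consistent}
(\rho_p,\zeta_p)(y,t)=\int\big(|z_p^F(y,t;s)|^2,\ z_p^F(y,t;s)^2\big)\,d\pi_{p,y}^F(s).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma(F)$ be the field defined by the right side. The conditions (K1) and (K2) are preserved by averaging, so Lemma \ref{follow} gives $\Gamma(\K)\subset\K$. By \eqref{apriori} and \eqref{lip}, the map $\Gamma$ is continuous and the fields in $\Gamma(\K)$ are uniformly Lipschitz in $(y,t)$. Hence $\Gamma(\K)$ is relatively compact, and Schauder's theorem provides a fixed point.
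\end{proof}

It remains to replace the probability measures by rapidly oscillating functions.

\begin{proof}[Proof of Proposition \ref{reverse}]
Fix $N$ so large that $e_Q<\varepsilon$, and let $F$ be given by Lemma \ref{fixed}. There are functions $s_p^\ell\in C_c^\infty((0,1))$, $\ell\ge1$, with values in $[0,\sqrt{2M}]$, such that
\begin{equation}\label{young}
\lim_{\ell\to\infty}\int_Yg(y,s_p^\ell(y))\,dy=\int_Y\int g(y,s)\,d\pi_{p,y}^F(s)\,dy
\end{equation}
for every continuous $g$ and every interval $Y\subset[0,1]$. Indeed, divide $[0,1]$ into $\ell$ equal intervals. On the one with left endpoint $y$, take a function whose distribution under normalized Lebesgue measure is $\pi_{p,y}^F$. Then approximate the result within $1/\ell$ in $L^1$ by a function in $C_c^\infty((0,1))$ with values in $[0,\sqrt{2M}]$. Since $\pi_{p,y}^F$ depends continuously on $y$, \eqref{young} follows.

Put $\tilde b_p^\ell(y,t)=z_p^F(y,t;s_p^\ell(y))$ and $F^\ell=(|\tilde b_p^\ell|^2,(\tilde b_p^\ell)^2)_p$. By \eqref{apriori}, these functions are bounded and Lipschitz in $t$, uniformly in $\ell$. From \eqref{prim}, \eqref{young} and \eqref{consistent} we see that $P_p^{F^\ell}\to P_p^F$ pointwise. The convergence is uniform, because the functions $P_p^{F^\ell}$ are uniformly Lipschitz. By \eqref{parts}, we may replace $F$ by $F^\ell$ in the integral equation for $\tilde b_p^\ell$, with an error that tends to zero uniformly:
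\[
\tilde b_p^\ell(y,t)=s_p^\ell(y)-\frac iN\int_0^t\Big(\frac32|\tilde b_p^\ell|^2\tilde b_p^\ell+2R_p^{F^\ell}\tilde b_p^\ell+Z_p^{F^\ell}\overline{\tilde b_p^\ell}\Big)dt'+o(1).
\]
Without the last term, this is the integral form of \eqref{res} for the ansatz \eqref{ansatz}. Its nonlinearity is Lipschitz on bounded sets in the uniform norm. By Gronwall's inequality, for large $\ell$ the exact solution $b^\ell$ with data $(s_p^\ell)_p$ exists on $[0,T_*]$, and $b^\ell-\tilde b^\ell\to0$ uniformly.

A bounded solution of a semilinear hyperbolic system with smooth data is smooth. Moreover, $b_p^\ell(y,\cdot)$ vanishes wherever $s_p^\ell(y)$ does. So \eqref{ansatz} defines a smooth, compactly supported solution $(a_j^\ell)$ of \eqref{res}, and
\[
\lim_{\ell\to\infty}\|a_j^\ell(t)\|_{L^2}^2=\frac1N\sum_{p:\,c_p=c_j}\int_0^1\rho_p(y,t)\,dy .
\]
By \eqref{consistent}, \eqref{track} and \eqref{targets}, the right side is within $e_Q$ of $\mu_j$ at $t=0$, and within $e_Q$ of $\mu_{n-j}$ at $t=T_*$. We conclude by taking $\ell$ large.
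\end{proof}

\section{Growth of Sobolev norms - Proof of theorems \ref{thm-transfer} and \ref{thm-growth}}\label{S5}

\begin{proof}[Proof of Theorem \ref{thm-transfer}]
By Lemma \ref{seeds}, choose $n$ with $\sum_{r=1}^n\mu_r<\varepsilon/2$. Proposition \ref{reverse}, applied with $\varepsilon/(2n+2)$, gives a solution of \eqref{res} such that
\[
\sum_j\|a_j(0)\|_{L^2}^2<M+\varepsilon,\qquad\|a_0(0)\|_{L^2}^2>M-\varepsilon,\qquad\|a_n(T_*)\|_{L^2}^2>M-\varepsilon .
\]
Recall that $k_0=k$ and $k_n=K$. For small $\lambda$, the solution $u^\lambda$ of Proposition \ref{wkb} has all the required properties, with $T=T_*/\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-growth}]
The norm of $X$ is $\|w\widehat f\|_{L^2}$, where $w$ is continuous and $\inf w>0$. For an integer $m\ge1$ let
\[
\mathcal O_m=\{f\in X:\ \|\Phi(D)S(t)f\|_{L^2}>m\text{ for some }t>m\}.
\]
This set is open, because $S(t)$ is continuous from $X$ to $L^2$ and $f\mapsto\|\Phi(D)f\|_{L^2}\in[0,\infty]$ is lower semicontinuous on $L^2$. By Baire's theorem and the time reversal of Section \ref{S2}, it suffices to show that $\mathcal O_m$ is dense.

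Fix $f\in X$ with $\widehat f$ compactly supported; such functions are dense in $X$. Let $M>0$. Choose $K>1$ so that $\Phi(\xi)^2\ge2m^2/M$ for $|\xi|\ge K-1$. Then choose $0<\varepsilon<\min\{M/2,1/m\}$ so that $2\varepsilon\max_{|\xi|\le K+1}w^2\le M$. Let $g$ and $T>m$ be the datum and the time given by Theorem \ref{thm-transfer} with $k=1$. The mass of $\widehat g$ outside $[-2,2]$ is at most $2\varepsilon$, so
\begin{equation}\label{small}
\|g\|_X^2\le2M\max_{|\xi|\le2}w^2+M .
\end{equation}

Let $g_y=g(\cdot-y)$ and $U_y(t)=S(t)f+S(t)g_y$. This function solves \eqref{eq} up to an error consisting of mixed cubic terms. For each $t$ these tend to zero in $H^1$ as $y\to\infty$, since $C_c^\infty$ is dense in the algebra $H^1$. By dominated convergence, the error tends to zero in $L^1([0,T];H^1)$. Lemma \ref{stab} gives
\[
\|S(T)(f+g_y)-S(T)f-S(T)g_y\|_{H^1}\longrightarrow0 .
\]
Let $\Pi$ be the Fourier projection onto $|\xi|\ge K-1$. The functions $S(T)g_y$ are translates of $S(T)g$, so they tend weakly to zero. Therefore
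\[
\lim_{y\to\infty}\|\Pi S(T)(f+g_y)\|_{L^2}^2=\|\Pi S(T)f\|_{L^2}^2+\|\Pi S(T)g\|_{L^2}^2>\frac M2 .
\]
It follows that $f+g_y\in\mathcal O_m$ for large $y$. Since $\|g_y\|_X=\|g\|_X$ and $M$ is arbitrary in \eqref{small}, $f$ lies in the closure of $\mathcal O_m$.
\end{proof}

\section{Almost conserved quantity - Proof of Theorem \ref{thm-radius}}\label{S6}

For a solution of \eqref{eq}, define
\[
M_\sigma(t)=\int\cosh(2\sigma\xi)|\widehat u(\xi,t)|^2d\xi,\qquad\text{so that}\qquad M_\sigma(t)\le\|u(t)\|_{G^{\sigma,0}}^2\le2M_\sigma(t).
\]

\begin{proposition}\label{acl}
Let $\sigma>0$. In the setting of Lemma \ref{lwp}, there is an absolute constant $C_1$ such that
\[
|M_\sigma(t)-M_\sigma(0)|\le C_1\sigma^2A^4,\qquad0\le t\le T_0 .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lwp} and approximation, we may assume that $u\in C([0,T_0];G^{\sigma,3})$. For a symbol $m$, write
\[
\Lambda(m)=\frac1{2\pi}\int_{\xi_1+\dots+\xi_4=0}m\;\widehat u(\xi_1)\widehat{\overline u}(\xi_2)\widehat u(\xi_3)\widehat{\overline u}(\xi_4)\,d\xi_1d\xi_2d\xi_3 .
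\]
Put $\omega_1=\xi_1+\xi_2$, $\omega_2=\xi_1+\xi_4$ and $\omega_3=\xi_1+\xi_3$. On the domain of integration,
\[
\omega_1+\omega_2=\xi_1-\xi_3,\qquad\omega_1-\omega_2=\xi_2-\xi_4,\qquad\omega_1\omega_2=\xi_2\xi_4-\xi_1\xi_3 .
\]
Using \eqref{eq}, symmetrizing, and applying the addition formulas, we find
\[
M_\sigma'=\frac i2\Lambda\Big(\sum_{j=1}^4(-1)^{j+1}\cosh(2\sigma\xi_j)\Big)=2i\Lambda\big(\sinh(\sigma\omega_1)\sinh(\sigma\omega_2)\cosh(\sigma\omega_3)\big).
\]
Let $\mathbb E$ denote the uniform average over $h=(h_1,h_2,h_3)\in[-\sigma,\sigma]^2\times\{\pm\sigma\}$. Then
\begin{equation}\label{Mprime}
M_\sigma'=2i\sigma^2\,\mathbb E\,\Lambda\big(\omega_1\omega_2\,e^{h\cdot\omega}\big).
\end{equation}
We have $h\cdot\omega=(h_1+h_2+h_3)\xi_1+h_1\xi_2+h_3\xi_3+h_2\xi_4$, and any two of these four coefficients differ by at most $2\sigma$. Subtracting the midpoint of their range, we can write $h\cdot\omega=\sum\kappa_j\xi_j$ on the domain of integration, with $|\kappa_j|\le\sigma$.

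Let $f_j=e^{\kappa_jD}u$ for $j=1,3$ and $f_j=e^{\kappa_jD}\overline u$ for $j=2,4$, and set
\[
H_h(t)=\iint_{x>x'}(f_1f_3)(x,t)\,(f_2f_4)(x',t)\,dx\,dx' .
\]
By \eqref{lwp-bound}, $|H_h|\le CA^4$. By \eqref{shift} and \eqref{tri}, $\p_tf_j=\p_x^3f_j+G_j$ with
\[
\|G_j\|_{L^1_tL^2_x}\le CT_0^{2/3}A^3\le CA .
\]
Use the identity $f'''g+fg'''=((fg)''-3f'g')'$ for both products in $H_h$. After integration by parts the terms with $(fg)''$ cancel, and we get
\[
H_h'=3\int\big(\p_xf_1\,\p_xf_3\,f_2f_4-f_1f_3\,\p_xf_2\,\p_xf_4\big)dx+E_h=3\Lambda\big(\omega_1\omega_2\,e^{h\cdot\omega}\big)+E_h,
\]
where $|E_h|\le CA^3\sum_j\|G_j\|_{L^2}$. Thus \eqref{Mprime} becomes $M_\sigma'=\frac{2i}3\sigma^2\,\mathbb E(H_h'-E_h)$. Integration in time finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-radius}]
Since $\sigma|\xi|\le e^{\sigma|\xi|}$, we have $\sigma_B(t)\le B/\|\p_xv(t)\|_{L^2}$. So (i) follows from Theorem \ref{thm-growth}.

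For (ii), let $u_0\ne0$, $A=2\|u_0\|_{G^{\sigma_0,0}}$, $T_0=c_0A^{-3}$ and $0<\sigma\le\sigma_0$. Then $M_\sigma(0)\le A^2/4$. Whenever $M_\sigma(t)\le A^2/2$, we have $\|u(t)\|_{G^{\sigma,0}}\le A$. In that case Lemma \ref{lwp} and Proposition \ref{acl} continue the solution in $G^{\sigma,0}$ to $[t,t+T_0]$, and $M_\sigma$ increases there by at most $C_1\sigma^2A^4$. The iteration reaches the time $T$ provided that
\[
(1+T/T_0)\,C_1\sigma^2A^4\le A^2/4 .
\]
This holds for $\sigma=\sigma(T)=\min\{\sigma_0,c(1+T)^{-1/2}\}$, with $c$ depending only on $A$.

Returning to \eqref{tNLS} and adjusting $c$, we obtain $v\in C([-T,T];G^{\sigma(T),0})$, with norm bounded by a constant $A'$ independent of $T$. Given $B>\|v_0\|_{L^2}$, choose $\vartheta\in(0,1)$ with $\|v_0\|_{L^2}^{1-\vartheta}(A')^\vartheta\le B$. H\"older's inequality and conservation of mass give $\|v(t)\|_{G^{\vartheta\sigma(|t|),0}}\le B$, that is, $\sigma_B(t)\ge\vartheta\,\sigma(|t|)$.
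\end{proof}

\begin{thebibliography}{99}

\bibitem{Agr} G. Agrawal, {\em Nonlinear Fiber Optics}, 4th ed., Academic Press (2007).

\bibitem{AA} S. Aubry, G. Abramovici, {\em Chaotic trajectories in the standard map. The concept of anti-integrability}, Phys. D {\bf 43} (1990) 199--219.

\bibitem{BC} M. Baldasso, S. Correia, {\em Nonlinear smoothing implies improved lower bounds on the radius of spatial analyticity for nonlinear dispersive equations}, arXiv:2507.13083.

\bibitem{BGK} J. L. Bona, Z. Gruji\'c, H. Kalisch, {\em Algebraic lower bounds for the uniform radius of spatial analyticity for the generalized KdV equation}, Ann. Inst. H. Poincar\'e C {\bf 22} (2005) 783--797.

\bibitem{Bou} J. Bourgain, {\em Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume (2000) 32--56.

\bibitem{Car} X. Carvajal, {\em Local well-posedness for a higher order nonlinear Schr\"odinger equation in Sobolev spaces of negative indices}, Electron. J. Differential Equations {\bf 2004} (2004) 1--10.

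\bibitem{CP} X. Carvajal, M. Panthee, {\em Sharp global well-posedness for the cubic nonlinear Schr\"odinger equation with third order dispersion}, J. Fourier Anal. Appl. {\bf 30} (2024) 25.

\bibitem{Chen1} X. Chen, {\em Infinite cascades for the cubic nonlinear half-wave equation on the line}, arXiv:2609.27813.

\bibitem{Chen2} X. Chen, {\em Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, {\em Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. {\bf 181} (2010) 39--113.

\bibitem{DMT} T. Dufera, S. Mebrate, A. Tesfahun, {\em On the persistence of spatial analyticity for the beam equation}, J. Math. Anal. Appl. {\bf 509} (2022) 126001.

\bibitem{FP} R. O. Figueira, M. Panthee, {\em Decay of the radius of spatial analyticity for the modified KdV equation and the nonlinear Schr\"odinger equation with third order dispersion}, NoDEA {\bf 31} (2024) 68.

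\bibitem{GG} P. G\'erard, S. Grellier, {\em The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque {\bf 389} (2017).

\bibitem{GL} P. G\'erard, E. Lenzmann, {\em The Calogero--Moser derivative nonlinear Schr\"odinger equation}, Comm. Pure Appl. Math. {\bf 77} (2024) 4008--4062.

\bibitem{GP} P. G\'erard, A. Pushnitski, {\em An inverse problem for Hankel operators and turbulent solutions of the cubic Szeg\H{o} equation on the line}, arXiv:2202.03783.

\bibitem{Get} T. Getachew, {\em New lower bounds on the radius of spatial analyticity for the third-order nonlinear Schr\"odinger equation}, J. Appl. Math. (2026) 2851779.

\bibitem{Hani} Z. Hani, {\em Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. {\bf 211} (2014) 929--964.

\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, N. Visciglia, {\em Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi {\bf 3} (2015) e4.

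\bibitem{HW} J. Huang, M. Wang, {\em New lower bounds on the radius of spatial analyticity for the KdV equation}, J. Differential Equations {\bf 266} (2019) 5278--5317.

\bibitem{JMR} J.-L. Joly, G. M\'etivier, J. Rauch, {\em Resonant one dimensional nonlinear geometric optics}, J. Funct. Anal. {\bf 114} (1993) 106--231.

\bibitem{KP} T. Kappeler, J. P\"oschel, {\em On the periodic KdV equation in weighted Sobolev spaces}, Ann. Inst. H. Poincar\'e C {\bf 26} (2009) 841--853.

\bibitem{KPV} C. E. Kenig, G. Ponce, L. Vega, {\em Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. {\bf 40} (1991) 33--69.

\bibitem{KSM} P. Kirrmann, G. Schneider, A. Mielke, {\em The validity of modulation equations for extended systems with cubic nonlinearities}, Proc. Roy. Soc. Edinburgh Sect. A {\bf 122} (1992) 85--91.

\bibitem{MPT} D. McLaughlin, G. Papanicolaou, L. Tartar, {\em Weak limits of semilinear hyperbolic systems with oscillating data}, Lecture Notes in Phys. {\bf 230}, Springer (1985) 277--289.

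\bibitem{Sch} D. Schmeidler, {\em Equilibrium points of nonatomic games}, J. Statist. Phys. {\bf 7} (1973) 295--300.

\bibitem{SS} S. Selberg, D. O. da Silva, {\em Lower bounds on the radius of spatial analyticity for the KdV equation}, Ann. Henri Poincar\'e {\bf 18} (2017) 1009--1023.

\end{thebibliography}
\end{document}
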